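\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\cC{\mathcal{C}}
\def\cB{\mathcal{B}}
\def\cF{\mathcal{F}}
\def\cI{\mathcal{I}}
\def\cN{\mathcal{N}}
\def\cY{\mathcal{Y}}
\def\Id{\mathrm{Id}}
\def\eps{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}

\title[A sharp approximate Liv\v{s}ic theorem]
{A sharp approximate Liv\v{s}ic theorem in higher regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ generate a smooth transitive Anosov flow. We construct a linear
projection which has the coboundaries as its kernel and is bounded on every
H\"older--Zygmund space $\cC^r$, $r>0$. We deduce that a function $f$ with
$\norm{f}_{\cC^r}\le 1$, whose averages over closed orbits are at most $\eps$,
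can be written as $f=Xu+h$ with $u$ bounded in $\cC^r$ and
$\norm{h}_{\cC^s}\le C(\eps\log(1/\eps))^{1-s/r}$ for $0<s<r$. Only orbits of
length $O(\log(1/\eps))$ are needed, and the bound is optimal, logarithm
included. This answers a question of Lefeuvre. We obtain the same estimate for
matrix cocycles, with no bunching or smallness hypothesis.
\end{abstract}

\maketitle

\section{Introduction}

Let $(\varphi_t)$ be a transitive $C^\infty$ Anosov flow on a closed connected
manifold $M$, with generator $X$. A function $f$ is a \emph{coboundary} if
$f=Xu$ for some continuous $u$. By Liv\v{s}ic's theorem \cite{Liv71,Liv72}, a
H\"older function is a coboundary exactly when its \emph{periods}
$\int_\gamma f$ vanish for all closed orbits $\gamma$. In inverse problems one
usually knows only that finitely many periods are small. One then looks for a
decomposition
\begin{equation}\label{eq:dec}
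f=Xu+h
\end{equation}
in which $h$ is small and $u$ is under control. Three lines of work bear on
this problem.

\emph{$\circ$ Regularity of exact solutions.} De la Llave, Marco and Moriy\'on
\cite{LMM} proved that $u$ is smooth when $Xu$ is. Other proofs are due to
Journ\'e \cite{Jo}, Hurder and Katok \cite{HK}, and Guillarmou \cite{Gu}.
Guedes Bonthonneau and Lefeuvre \cite{GBL} bounded $u$ in terms of $Xu$ in
H\"older--Zygmund norms. These estimates concern functions that are already
known to be coboundaries.

\emph{$\circ$ Approximate solutions.} S.~Katok \cite{Kat} obtained
\eqref{eq:dec} for contact flows in dimension three when all periods up to a
given length vanish. Gou\"ezel and Lefeuvre \cite{GL} treated all transitive
Anosov flows. They showed that if $f$ is bounded in a H\"older norm and its
averages over the closed orbits of length at most $\eps^{-1/2}$ are at most
$\eps$, then $h=O(\eps^\tau)$ in a weaker H\"older norm, for some $\tau>0$.
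Their $u$ and $h$ are only H\"older, however smooth $f$ may be. Lefeuvre asked
whether, for $\norm{f}_{C^k}\le1$ and all periodic averages at most $\eps$, the
remainder can also be made polynomially small in a norm of high regularity. The
question is recorded by DeWitt, Durham, Marshall Reber and O'Hare \cite{DDMO},
who also describe related work of Drach and Kaloshin on expanding circle maps.
Theorem~D of \cite{DDMO} is an approximate Liv\v{s}ic theorem in higher
regularity, and is the result closest to ours. It is proved by an iteration
which, as its authors point out, does not control the $C^k$ norm of the
coboundary.

\emph{$\circ$ Non-commutative groups.} Kalinin \cite{Kal} extended
Liv\v{s}ic's theorem to arbitrary H\"older matrix cocycles. Ceki\'c and
Lefeuvre \cite{CL} proved an approximate version in H\"older norms for unitary
cocycles.

We answer Lefeuvre's question and find the exact rate. The decomposition that
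we use is linear in $f$, loses no derivatives, and does not depend on the
regularity of $f$ or on the size of its periods. These features allow us to
pass to matrix cocycles by a fixed point argument.

\subsection{Main results}
We write $\norm{\cdot}_r$ for the norm of the H\"older--Zygmund space $\cC^r$
(see Section~\ref{sec:spaces}). For $r=k+\alpha$, with $k\ge0$ an integer and
$0<\alpha<1$, this is the usual space $C^{k,\alpha}$.

\begin{theorem}\label{thm:split}
There is a linear operator $L$ on the space of H\"older functions on $M$ such
that:
\begin{itemize}
\item[(a)] $L$ and $P=\Id-XL$ are bounded on $\cC^r$ for every $r>0$;
\item[(b)] if $u$ is continuous and differentiable along the flow, and $Xu$ is
H\"older, then $LXu-u$ is constant.
\end{itemize}
\end{theorem}

Thus $P^2=P$, and the kernel of $P$ consists of the coboundaries. Up to a
constant factor, $Pf$ has the least $\cC^r$ norm in the cohomology class of
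$f$, for all $r$ at once. In particular $XC^\infty(M)$ is complemented in
$C^\infty(M)$, and a class that has a $\cC^r$ representative for each $r$ has a
smooth one.

Closed orbits are not required to be primitive, and $\ell(\gamma)$ denotes the
length of $\gamma$. With the convention $\max\emptyset=0$, put
\[
E_T(f)=\max\Big\{\Big|\int_\gamma f\Big| : \ell(\gamma)\le T\Big\}.
\]

\begin{theorem}\label{thm:approx}
There is $c>0$, depending only on the flow, with the following property. Given
$0<s<r$, there is $C$ such that, whenever $\norm{f}_r\le1$, the functions
$u=Lf$ and $h=Pf$ satisfy $f=Xu+h$, $\norm{u}_r+\norm{Xu}_r\le C$, and
\[
\norm{h}_s\le C\big(E_T(f)+e^{-crT}\big)^{1-s/r}\quad\text{for every }T>0.
\]
In particular, if $0<\eps<1/2$ and $|\int_\gamma f|\le\eps\,\ell(\gamma)$ for
all $\gamma$ with $\ell(\gamma)\le (cr)^{-1}\log(1/\eps)$, then
\[
\norm{h}_s\le C\big(\eps\log(1/\eps)\big)^{1-s/r}.
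\]
\end{theorem}

No other decomposition does better, even if all closed orbits are used. The
case $s=r$ of the next theorem shows that $h$ cannot be made small in the norm
in which $f$ is bounded.

\begin{theorem}\label{thm:sharp}
Given $0<s\le r$, there is $c'>0$ such that for every small $\eps>0$ some
$f\in C^\infty(M)$ has the following properties: $\norm{f}_r\le1$;
$|\int_\gamma f|\le\eps\,\ell(\gamma)$ for all $\gamma$; and every
decomposition $f=Xu+h$, with $u$ continuous and $h\in\cC^s$, satisfies
\[
\norm{h}_s\ge c'\big(\eps\log(1/\eps)\big)^{1-s/r}.
\]
\end{theorem}

Now let $G\subset GL(d,\R)$ be a closed subgroup with Lie algebra
$\mathfrak g$. A map $A:M\to\mathfrak g$ generates a cocycle by
$\frac{d}{dt}A^t(x)=A(\varphi_tx)A^t(x)$ and $A^0(x)=\Id$. For $g:M\to G$, the
conjugate cocycle $g(\varphi_tx)^{-1}A^t(x)g(x)$ is generated by
\[
g^*A=g^{-1}Ag-g^{-1}Xg.
\]
Put $D_T(A)=\max\{\norm{A^t(p)-\Id}:\varphi_tp=p,\ 0<t\le T\}$.

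\begin{theorem}\label{thm:matrix}
Given $0<s<r$ and $B>0$, there is $C$ such that for every
$A:M\to\mathfrak g$ with $\norm{A}_r\le B$ there is $g:M\to G$ satisfying
$\norm{g}_r+\norm{g^{-1}}_r+\norm{Xg}_r\le C$ and
\[
\norm{g^*A}_s\le C\big(D_T(A)+e^{-crT}\big)^{1-s/r}\quad\text{for every }T>0.
\]
\end{theorem}

Section~\ref{sec:prelim} lists the known facts that we use. The operator $L$ is
built in Section~\ref{sec:split}. Theorems~\ref{thm:approx} and~\ref{thm:sharp}
are proved in Section~\ref{sec:approx}, and Theorem~\ref{thm:matrix} in
Section~\ref{sec:matrix}.

\section{Preliminaries and Notations}\label{sec:prelim}

Let $n=\dim M$ and let $TM=E^s\oplus E^u\oplus\R X$ be the Anosov splitting.
Fix a Riemannian metric and a rate $\lambda>0$ at which the strong stable and
unstable leaves are contracted, in forward and backward time respectively. The
letter $C$ denotes a constant that may change from line to line. It may depend
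on the regularity exponents, but not on $T$ or on the function being estimated.

\subsection{H\"older--Zygmund spaces}\label{sec:spaces}
Let $\Delta_j$, $j\ge0$, be Littlewood--Paley projections on $\R^n$. For
$r\ge0$, the space $\cC^r=B^r_{\infty,\infty}$ has the norm
$\norm{u}_r=\sup_j2^{jr}\norm{\Delta_ju}_\infty$. It is defined on $M$ by means
of charts. Note that $\norm{\cdot}_0$ is weaker than the supremum norm
$\norm{\cdot}_\infty$. We use the following properties (see \cite{Tr} and
\cite[Chapter~2]{BCD}).
\begin{itemize}
\item Smooth diffeomorphisms and multiplication by smooth functions act
boundedly on $\cC^r$ for $r\ge0$. For $r>0$ one has
$\norm{u}_\infty\le C\norm{u}_r$.
\item For $0<s<r$,
\begin{equation}\label{eq:interp}
\norm{u}_s\le C\norm{u}_0^{1-s/r}\norm{u}_r^{s/r}.
\end{equation}
By Young's inequality it follows that, for all $\kappa,N>0$,
\begin{equation}\label{eq:young}
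e^{-sN}\norm{u}_s\le\kappa\norm{u}_0+C_\kappa e^{-rN}\norm{u}_r.
\end{equation}
\item Let $0<\alpha<r<R$ with $R$ an integer. A linear map which is bounded
from $\cC^\alpha$ to $\cC^\alpha$, and from the classical space $C^R$ to
$\cC^R$, is bounded on $\cC^r$. This is real interpolation.
\item Let $r>0$, let $\Psi$ be smooth with $\Psi(0)=0$, and let
$\norm{v}_\infty\le1$. Then
\begin{equation}\label{eq:moser}
\norm{\Psi(v)w}_r\le C\big(\norm{v}_\infty\norm{w}_r+\norm{v}_r\norm{w}_\infty\big).
\end{equation}
\end{itemize}
We call an operator \emph{smoothing} if it is bounded from $L^2(M)$ to $C^R(M)$
for every $R$.

\subsection{Foliation boxes}\label{sec:boxes}
Given $p\in M$, choose smooth coordinates $x=(x_1,\dots,x_n)$ centered at $p$
such that each vector $\partial_i(p)$ lies in $E^s$, $E^u$ or $\R X$. Let
$\cF_i$ be the foliation tangent to that bundle. Fix $i$ and write $x=(y,z)$,
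where $y$ collects the coordinates whose directions at $p$ are tangent to
$\cF_i$. A neighborhood of $p$, called a \emph{box}, is parametrized by
\[
(y,\tau)\mapsto(y,\psi(y,\tau)),\qquad \psi(0,\tau)=\tau,
\]
with $y$ and $\tau$ in small balls, so that the \emph{plaques}
$\{\tau=\text{const}\}$ lie in leaves of $\cF_i$. We need absolute continuity
in the following form \cite{LMM,dlL}:
\begin{quote}
Lebesgue measure on the box is $dx=J(y,\tau)\,dy\,d\tau$, where $J>0$, and the
functions $\psi$, $\log J$ and all their derivatives in $y$ are continuous and
bounded.
\end{quote}
A function on the box is \emph{leafwise smooth} if, in the coordinates
$(y,\tau)$, it is continuous and bounded together with all its
$y$-derivatives.

Let $V$ be differentiation along the plaques with respect to the coordinate
$x_i$, which is one of the components of $y$. Then $V=\partial_i+b\cdot\nabla$,
where $b$ is leafwise smooth, takes values in $\R^n$ and vanishes at $p$. If
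$a$ and $w$ are $C^1$ along plaques and $aw$ has compact support, then
\begin{equation}\label{eq:ibp}
\int (Va)\,w\,dx=-\int a\,(Vw+w\,V\!\log J)\,dx.
\end{equation}
We choose a neighborhood $U$ of $p$ which is relatively compact in each of the
boxes, and on which $|b|\le 1/(4n)$ for every $i$.

\subsection{Holonomies}\label{sec:hol}
Let $f$ be H\"older. As in \cite{KK}, define
\[
H_f(x,y)=
\begin{cases}
\int_0^\infty\big(f(\varphi_tx)-f(\varphi_ty)\big)\,dt&\text{if }y\in W^s(x),\\[2pt]
\int_0^\infty\big(f(\varphi_{-t}y)-f(\varphi_{-t}x)\big)\,dt&\text{if }y\in W^u(x),\\[2pt]
\int_0^{t}f(\varphi_{t'}x)\,dt'&\text{if }y=\varphi_tx.
\end{cases}
\]
Such a pair $(x,y)$ is a \emph{leg}. Its type, and the time $t$ in the third
case, are part of the data. If $f=Xu$ with $u$ continuous, then
$H_f(x,y)=u(y)-u(x)$.

On each plaque, the function $y\mapsto H_f(x,y)$ has $\alpha$-H\"older norm at
most $C\norm{f}_\alpha$ for $0<\alpha<1$. It has $C^R$ norm at most
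$C\norm{f}_{C^R}$ for each integer $R\ge1$. Indeed, on a stable plaque
$\varphi_t$ is a composition of uniformly smooth contractions, so its
derivatives of orders $1,\dots,R$ decay exponentially (see \cite{LMM}). The
unstable case is symmetric, and the flow case is immediate.

\subsection{Shadowing}\label{sec:shadow}
A \emph{segment} $(z,t)$ is the piece of orbit from $z$ to $\varphi_tz$. We use
two standard consequences of specification and exponential shadowing
\cite{Bo72,FH,GL}.
\begin{itemize}
\item[(S1)] There is $C_0$ such that, for all $x,y\in M$ and $N\ge1$, some
segment $(z,t)$ with $N\le t\le C_0N$ satisfies $d(z,x)\le e^{-N}$ and
$d(\varphi_tz,y)\le e^{-N}$.
\item[(S2)] Let $(z_i,t_i)$ be a cyclic sequence of at most three sufficiently
long segments, with $d(\varphi_{t_i}z_i,z_{i+1})\le\delta$ and $\delta$
sufficiently small. Then a closed orbit $\gamma$ follows the $i$-th segment at
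distance at most $C\delta e^{-\lambda\min\{t,t_i-t\}}$, with time shifts of at
most $C\delta$ between consecutive segments. Hence
$\ell(\gamma)\le1+\sum t_i$ and, for $0<\alpha<1$,
\[
\Big|\int_\gamma f-\sum_i\int_0^{t_i}f(\varphi_tz_i)\,dt\Big|
\le C\delta^\alpha\norm{f}_\alpha .
\]
\end{itemize}

\section{Proof of Theorem \ref{thm:split}}\label{sec:split}

Whether or not $f$ is a coboundary, its holonomies give a candidate for $u$ on
each plaque of each of the three foliations. A candidate is as regular as $f$
along its own plaques, but may be rough across them. We keep from each
candidate only the frequencies that oscillate along its plaques, and add up the
pieces. For $f=Xu$ this recovers $u$ up to a smoothing operator, which we then
remove.

Choose smooth functions $m_0,\dots,m_n$ on $\R^n$ with sum $1$, such that $m_0$
has compact support and each $m_i$, $i\ge1$, vanishes near $0$, is homogeneous
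of degree zero for large $|\xi|$, and is supported in the cone
$\{|\xi_i|\ge|\xi|/(2n)\}$. Let $U$ be as in Section~\ref{sec:boxes}, let
$\chi,\chi'\in C_c^\infty(U)$, and fix $i\ge1$. For a Borel function $w$ on the
box of $\cF_i$, put
\[
\cB w=\chi'\,m_i(D)(\chi w),
\]
where $m_i(D)$ is the Fourier multiplier. The operator $\cB$ is bounded on
$L^2$. The next lemma is a version, without loss of derivatives, of the
leafwise integration by parts used in \cite{LMM,HK}.

\begin{lemma}\label{lem:cone}
Let $R\ge0$ be an integer and let $0<\alpha<1$.
\begin{itemize}
\item[(i)] If $w$ is $C^R$ along plaques, then
$\norm{\cB w}_R\le C\max_{q\le R}\norm{V^qw}_\infty$.
\item[(ii)] If $w$ has $\alpha$-H\"older norm at most $1$ on every plaque, then
$\norm{\cB w}_\alpha\le C$.
\item[(iii)] If $w$ is constant on plaques, then
$\norm{\cB w}_R\le C\norm{w}_{L^2}$.
\end{itemize}
\end{lemma}

\begin{proof}
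It suffices to estimate $\Delta_jm_i(D)(\chi w)$ for large $j$. This function
has the form
\[
\cI(k,a,w)(x)=\int2^{jn}\,k\big(b(x'),2^j(x-x')\big)\,a(x')\,w(x')\,dx',
\]
where the pair $(k,a)$ is independent of $j$ and belongs to the following
class. The function $a$ is leafwise smooth and supported in
$\operatorname{supp}\chi$. The Fourier transform $\hat k(b,\xi)$ of
$k(b,\cdot)$ is smooth in $(b,\xi)$ for $|b|\le1/(4n)$, and $\xi$ ranges on its
support over a fixed compact subset of the cone, not containing $0$. For any
such pair the functions $k(b,\cdot)$ are uniformly Schwartz, so
\begin{equation}\label{eq:trivial}
\norm{\cI(k,a,w)}_\infty\le C\norm{w}_\infty,\qquad
\norm{\cI(k,a,w)}_\infty\le C2^{jn/2}\norm{w}_{L^2}.
\end{equation}

On the cone we have $|\xi_i+b\cdot\xi|\ge|\xi|/(4n)$. Hence
$\hat k_1=\hat k/\big(\sqrt{-1}\,(\xi_i+b\cdot\xi)\big)$ defines a kernel of
the same class, with $(\partial_i+b\cdot\nabla)k_1(b,\cdot)=k(b,\cdot)$. If $V$
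acts on the variable $x'$ and all kernels are evaluated at
$(b(x'),2^j(x-x'))$, then
\[
V[k_1]=-2^jk+\sum_l(Vb_l)\,\partial_{b_l}k_1 .
\]
By \eqref{eq:ibp},
\[
2^j\cI(k,a,w)=\cI(k_1,a,Vw)+\cI(k_1,Va+aV\!\log J,w)
+\sum_l\cI(\partial_{b_l}k_1,aVb_l,w).
\]
After $R$ steps, $2^{jR}\cI(k,a,w)$ is a finite sum of terms $\cI(k',a',V^qw)$,
with $q\le R$ and with $(k',a')$ in the same class and independent of $j$.
Now (i) follows from the first bound in \eqref{eq:trivial}. If $Vw=0$, the
second bound, applied after $R+n$ steps, gives (iii).

For (ii), mollify $w$ in the variable $y$ at scale $2^{-j}$. On $U$ this gives
$w=w'+w''$, with $|w'|\le1$, $|Vw'|\le C2^{j(1-\alpha)}$ and
$|w''|\le C2^{-j\alpha}$. The estimates for $R=1$ and $R=0$ then give
$\norm{\cI(k,a,w)}_\infty\le C2^{-j\alpha}$.
\end{proof}

We now build $L$ in three steps.

\smallskip\noindent\emph{Step 1: gluing the candidates.}
Cover $M$ by finitely many sets $U_e$ as above. Let $(\chi_e)$ be a subordinate
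smooth partition of unity, and let $\chi_e'\in C_c^\infty(U_e)$ equal $1$ on
$\operatorname{supp}\chi_e$. Each pair $\iota=(e,i)$ with $1\le i\le n$ gives a
box and an operator $\cB_\iota$. For $x$ in this box, let $x_y$ be the point of
the plaque of $x$ with first coordinate $y$. Choose a smooth, compactly
supported probability density $\beta_\iota(y)$ and put
\[
\Pi_\iota u(x)=\int\beta_\iota(y)\,u(x_y)\,dy,\qquad
w_\iota f(x)=\int\beta_\iota(y)\,H_f(x_y,x)\,dy .
\]
Define
\[
L_0f=\sum_\iota\cB_\iota w_\iota f,\qquad
K_0u=\sum_e\chi_e'\,m_0(D)(\chi_eu)+\sum_\iota\cB_\iota\Pi_\iota u .
\]
By Section~\ref{sec:hol}, parts (i) and (ii) of Lemma~\ref{lem:cone}, and
interpolation, $L_0$ is bounded on $\cC^r$ for every $r>0$. Since $\log J$ is
bounded, $\Pi_\iota$ is bounded on $L^2$. Hence $K_0$ is smoothing by part
(iii). Since $\sum_{i\ge0}m_i=1$,
\begin{equation}\label{eq:K0}
u-K_0u=\sum_\iota\cB_\iota(u-\Pi_\iota u).
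\end{equation}
In particular $K_01=1$.

\smallskip\noindent\emph{Step 2: averaging along the flow.}
Fix $\theta\in C_c^\infty((0,1))$ with integral $1$, and put
\[
Su=\int\theta(t)\,u\circ\varphi_t\,dt,\qquad
Qf=-\int\theta(t)\int_0^tf\circ\varphi_{t'}\,dt'\,dt .
\]
Then
\begin{equation}\label{eq:XS}
XSu=-\int\theta'(t)\,(u\circ\varphi_t-u)\,dt,\qquad XQf=f-Sf .
\end{equation}
So $S$, $Q$, $XS$ and $XQ$ are bounded on $L^2$ and on $\cC^r$ for all $r\ge0$.
The operator $K=SK_0$ is smoothing, and $K1=1$.

\smallskip\noindent\emph{Step 3: removing the smoothing error.}
Let $\delta>0$. By transitivity there is a finite $\delta$-dense set of points
$x_l=\varphi_{t_l}x_0$ with $t_l\ge0$. Let $(\rho_l)$ be a smooth partition of
unity subordinate to the balls $B(x_l,2\delta)$. Let $\sigma$ be a smooth
probability measure, supported so close to $x_0$ that
$\varphi_{t_l}(\operatorname{supp}\sigma)\subset B(x_l,\delta)$ for all $l$.
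Put $\bar u=\int u\,d\sigma$ and
\[
Iu=\sum_l\rho_l\int u\circ\varphi_{t_l}\,d\sigma,\qquad
\tilde If=\sum_l\rho_l\int\!\!\int_0^{t_l}f\circ\varphi_t\,dt\,d\sigma .
\]
Then $I1=1$ and $\norm{u-Iu}_\infty\le3\delta\norm{u}_{C^1}$. The operator
$F=K(\Id-I)$ is smoothing. Since $K$ does not depend on $\delta$, we may fix
$\delta$ so small that $F$ has norm at most $1/2$ on $C^1(M)$. The series
$Z=\sum_{q\ge1}F^q$ then converges as an operator from $L^2$ to $C^1$. It is
smoothing, because $Z=F+FZ$, and
\begin{equation}\label{eq:Z}
Z(\Id-F)=F,\qquad Z1=0 .
\end{equation}
Finally, set
\[
\Lambda=SL_0+Q+K\tilde I,\qquad L=\Lambda+Z\Lambda .
\]
By Steps 1 and 2, both $L$ and $XL$ are bounded on $\cC^r$ for every $r>0$.
This proves part (a) of Theorem~\ref{thm:split}.

\smallskip
We prove part (b) in a stable form, which is also the main step towards
Theorem~\ref{thm:approx}. Call a leg \emph{short} if it lies in a plaque of one
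of the chosen boxes, or if it is a flow leg with
$0\le t\le\max\{1,\max_l t_l\}$. Given $\eta\ge0$, a bounded Borel function $u$
is an \emph{$\eta$-primitive} of $f$ if
\[
|u(y)-u(x)-H_f(x,y)|\le\eta\quad\text{for every short leg }(x,y).
\]

\begin{proposition}\label{prop:stable}
If a H\"older function $f$ has an $\eta$-primitive $u$, then
\[
\norm{Lf-(u-\bar u)}_0+\norm{Pf}_0\le C\eta ,
\]
where $C$ is independent of $f$, $u$ and $\eta$.
\end{proposition}

\begin{proof}
Write $O(\eta)$ for a function whose norms in $\cC^0$ and in $L^2$ are both at
most $C\eta$. This class of errors is preserved by $S$, by $XS$, and by
smoothing operators such as $K$, $XK$, $Z$ and $XZ$.

Integrating the hypothesis and using \eqref{eq:XS}, we see that each of the
functions
\[
w_\iota f-(u-\Pi_\iota u),\qquad Qf-(u-Su),\qquad
\tilde If-(Iu-\bar u),\qquad XSu-Sf
\]
is bounded pointwise by $C\eta$. By \eqref{eq:K0} and Lemma~\ref{lem:cone}(i)
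with $R=0$, the first of these bounds gives $L_0f=u-K_0u+O(\eta)$. Therefore
\begin{align*}
\Lambda f&=(Su-Ku)+(u-Su)+(KIu-\bar u)+O(\eta)=u-Fu-\bar u+O(\eta),\\
X\Lambda f&=(Sf-XKu)+(f-Sf)+XKIu+O(\eta)=f-XFu+O(\eta).
\end{align*}
By the first line and \eqref{eq:Z}, we have $Z\Lambda f=Fu+O(\eta)$ and
$XZ\Lambda f=XFu+O(\eta)$. Adding, we obtain $Lf=u-\bar u+O(\eta)$ and
$XLf=f+O(\eta)$.
\end{proof}

If $u$ is continuous and $Xu$ is H\"older, then $u$ is a $0$-primitive of $Xu$.
Hence $LXu=u-\bar u$, which completes the proof of Theorem~\ref{thm:split}.
\qed

\section{Approximate solutions and the optimal rate}\label{sec:approx}

\subsection{Proof of Theorem \ref{thm:approx}}
In Liv\v{s}ic's argument, $u$ is defined by integrating $f$ along a dense
orbit. We integrate instead along many segments of logarithmic length. The
resulting function is discontinuous, which Proposition~\ref{prop:stable}
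allows.

\begin{proposition}\label{prop:primitive}
There are $c,T_0>0$, depending only on the flow, such that for $0<\alpha<1$ and
$T\ge T_0$ every $f\in\cC^\alpha$ has an $\eta$-primitive with
\[
\eta=4E_T(f)+Ce^{-c\alpha T}\norm{f}_\alpha .
\]
\end{proposition}

\begin{proof}
Put $C_1=2+2/\lambda$, $c=(2C_0+C_1+1)^{-1}$ and $N=cT$, and assume that $N$ is
large. Partition $M$ into finitely many Borel sets of diameter at most
$e^{-N}$. For each of them, use (S1) to choose a segment that starts within
$e^{-N}$ of $x_0$ and ends within $e^{-N}$ of a point of the set. Let
$\omega_x$ be the segment chosen for the set containing $x$, and define
$u(x)=\int_{\omega_x}f$.

Suppose that $N\le t\le C_1N$, $d(x,z)\le e^{-N}$ and
$d(\varphi_tz,y)\le e^{-N}$. We claim that
\begin{equation}\label{eq:claim}
\Big|u(y)-u(x)-\int_0^tf(\varphi_{t'}z)\,dt'\Big|
\le2E_T(f)+Ce^{-\alpha N}\norm{f}_\alpha .
\end{equation}
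Indeed, let $\omega$ be a segment given by (S1), from near $y$ to near $x_0$.
The cyclic sequences $(\omega_x,(z,t),\omega)$ and $(\omega_y,\omega)$ have
jumps of size at most $3e^{-N}$. By (S2) they are shadowed by closed orbits of
length at most $(2C_0+C_1)N+1\le T$. So the integral of $f$ along either
sequence is at most $E_T(f)+Ce^{-\alpha N}\norm{f}_\alpha$ in absolute value.
Subtracting the two integrals gives \eqref{eq:claim}.

Now let $(x,y)$ be a short stable leg, and put $t=C_1N$. Then
$d(\varphi_tx,\varphi_ty)\le e^{-N}$. Apply \eqref{eq:claim} to the segments
$(x,t)$ and $(y,t)$, taking $\varphi_tx$ as the final point in both cases, and
subtract. This compares $u(y)-u(x)$ with
$\int_0^t(f(\varphi_{t'}x)-f(\varphi_{t'}y))\,dt'$, which differs from
$H_f(x,y)$ by at most $Ce^{-\alpha N}\norm{f}_\alpha$. For an unstable leg, use
the segments $(\varphi_{-t}x,t)$ and $(\varphi_{-t}y,t)$, with $\varphi_{-t}x$
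as the initial point in both cases. For a short flow leg $y=\varphi_tx$ we may
assume $t\ge0$, and we use the segments $(x,t+N)$ and $(y,N)$.
\end{proof}

Propositions~\ref{prop:stable} and~\ref{prop:primitive} give, for $0<r<1$,
\begin{equation}\label{eq:main}
\norm{Pf}_0\le C\big(E_T(f)+e^{-crT}\norm{f}_r\big)\quad\text{for all }T>0.
\end{equation}
For $T<T_0$ this inequality holds simply because $P$ is bounded on $\cC^r$.

To extend \eqref{eq:main} to $r\ge1$, apply it with exponent $1/2$ to $h=Pf$.
Since $Ph=h$, and $h$ has the same periods as $f$,
\[
\norm{h}_0\le CE_T(f)+Ce^{-cT/2}\norm{h}_{1/2}.
\]
By \eqref{eq:young}, the last term is at most
$\frac12\norm{h}_0+Ce^{-crT}\norm{h}_r$. As $\norm{h}_r\le C\norm{f}_r$, this
proves \eqref{eq:main} for every $r>0$.

The first assertion of Theorem~\ref{thm:approx} now follows from
Theorem~\ref{thm:split}(a), \eqref{eq:main} and \eqref{eq:interp}. For the
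second, take $T=(cr)^{-1}\log(1/\eps)$ and note that $E_T(f)\le\eps T$. \qed

\subsection{Proof of Theorem \ref{thm:sharp}}
Let $p$ be a non-periodic point that is homoclinic to a closed orbit. Since $p$
is not recurrent, it has a flow box $\Omega$, with coordinates $(t,z)$,
$|t|<3a$, in which $p=(0,0)$ and $X=\partial_t$, such that the orbit of $p$
meets $\Omega$ only in $\{z=0\}$. Choose $\theta_1\in C_c^\infty((a,2a))$ with
integral $1$, and a smooth function $\zeta$ supported in the unit ball of
$\R^{n-1}$ with $\zeta(0)=1$. For small $\delta>0$ put
\[
f_\delta(t,z)=\delta^r\,\theta_1(t)\,\zeta(z/\delta).
\]
Then $\norm{f_\delta}_r\le C$ by \eqref{eq:interp}, and $f_\delta$ has
Lipschitz constant at most $C\delta^{r-1}$.

Let $T_\delta=c_1\log(1/\delta)$, with $c_1>0$ small. A point at distance
$O(\delta)$ from $p$ stays within $\delta^{1/2}$ of $\varphi_tp$ for
$|t|\le T_\delta$. During that time, it can therefore meet
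$\operatorname{supp}f_\delta$ only on its current passage through $\Omega$. In
particular, two passages of an orbit through $\operatorname{supp}f_\delta$ are
separated by a time of at least $T_\delta/2$. Hence
\begin{equation}\label{eq:avg}
\Big|\int_\gamma f_\delta\Big|\le\frac{C\delta^r}{\log(1/\delta)}\,\ell(\gamma)
\quad\text{for every }\gamma .
\end{equation}
Taking $T=c^{-1}\log(1/\delta)$ in \eqref{eq:main}, we get
\begin{equation}\label{eq:upper}
\norm{Pf_\delta}_0\le C\delta^r .
\end{equation}

For a lower bound we use a small closed path of legs. Let $C_2$ be a large
constant, and choose $p_1\in W^s_{loc}(p)$ and $p_4\in W^u_{loc}(p)$ at
distance $C_2\delta$ from $p$. The local product structure gives
$p_2\in W^u_{loc}(p_1)$ and $p_3=\varphi_tp_2\in W^s_{loc}(p_4)$, where
$|t|=O(\delta)$ and both points are at distance $O(\delta)$ from $p$. The
projections of $E^s_p$ and $E^u_p$ to the $z$-space are transverse, and the
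bundles are continuous. So if $C_2$ is large enough, the $z$-coordinates of
$p_1,\dots,p_4$ all have norm greater than $\delta$. With $p_0=p_5=p$, put
\[
\Phi(h)=\sum_{i=0}^4H_h(p_i,p_{i+1}).
\]
The functional $\Phi$ vanishes on coboundaries, and
$|\Phi(h)|\le C\delta^\alpha\norm{h}_\alpha$ for $0<\alpha<1$.

In $\Phi(f_\delta)$, the passage of $p$ through $\Omega$ contributes
$\delta^r$. Nothing else contributes for $|t|\le T_\delta$. The remaining times
contribute at most
$C\delta^{r-1}\cdot\delta e^{-\lambda T_\delta}=o(\delta^r)$. Thus
$\Phi(Pf_\delta)=\Phi(f_\delta)\ge\delta^r/2$ for small $\delta$, and so
\[
\norm{Pf_\delta}_\alpha\ge C^{-1}\delta^{r-\alpha}.
\]
Fix $0<\alpha<\min\{s,1\}$. By \eqref{eq:interp} and \eqref{eq:upper},
\[
\delta^{r-\alpha}\le C\delta^{r(1-\alpha/s)}\norm{Pf_\delta}_s^{\alpha/s},
\]
that is, $\norm{Pf_\delta}_s\ge C^{-1}\delta^{r-s}$. If $f_\delta=Xu+h$ as in
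the statement, then $Ph=Pf_\delta$, and hence
$\norm{h}_s\ge C^{-1}\delta^{r-s}$.

Finally, given a small $\eps$, define $\delta$ by
$\delta^r=\eps\log(1/\eps)$. Then $\log(1/\delta)$ is comparable to
$\log(1/\eps)$. By \eqref{eq:avg}, a fixed small multiple of $f_\delta$ has the
required properties. \qed

\section{Matrix cocycles}\label{sec:matrix}

We let $L$ and $P$ act on $\mathfrak g$-valued functions coordinate by
coordinate. The condition $PA=A$ will play the part that the Coulomb condition
plays in Uhlenbeck's gauge fixing theorem \cite{Uh}. Let $\cY^r$ be the Banach
space of those $v\in\cC^r$ for which $Xv\in\cC^r$, with the norm
$\norm{v}_{\cY^r}=\norm{v}_r+\norm{Xv}_r$.

\subsection{Cocycles close to the identity}

\begin{proposition}\label{prop:gauge}
Let $0<\alpha<\min\{r,1\}$. There are $\rho,C>0$ such that for every
$A\in\cC^r(M,\mathfrak g)$ with $\norm{A}_\alpha\le\rho$ there is
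$v:M\to\mathfrak g$ with $\norm{v}_{\cY^r}\le C\norm{A}_r$ and
\[
\norm{(e^v)^*A}_0\le C\big(D_T(A)+e^{-crT}\norm{A}_r\big)
\quad\text{for every }T>0 .
\]
\end{proposition}

\begin{proof}
Write $(e^v)^*A=A-Xv+\cN(v)$, where
\[
\cN(v)=(e^{-v}Ae^v-A)-(e^{-v}Xe^v-Xv).
\]
The function $\cN(v)$ takes values in $\mathfrak g$. It has the form
$\Psi_1(v)A+\Psi_2(v)Xv$, where $\Psi_1$ and $\Psi_2$ are entire,
operator-valued, and vanish at $0$. We solve the equation
\begin{equation}\label{eq:fixed}
v=L\big(A+\cN(v)\big).
\end{equation}
By Theorem~\ref{thm:split}, $L$ is bounded from $\cC^\alpha$ to $\cY^\alpha$.
Since $\cC^\alpha$ is a Banach algebra, the right-hand side of
\eqref{eq:fixed} is a contraction of a ball of radius $C\rho$ in $\cY^\alpha$,
provided that $\rho$ is small. Let $v$ be its fixed point, and let $v_q$ be the
iterates starting from $0$. By \eqref{eq:moser},
\[
\norm{v_{q+1}}_{\cY^r}\le C\norm{A}_r+C\rho\norm{v_q}_{\cY^r}.
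\]
For small $\rho$ it follows that $\norm{v_q}_{\cY^r}\le C\norm{A}_r$ for all
$q$. The same bound holds for the limit $v$.

Put $A'=(e^v)^*A$. By \eqref{eq:fixed}, $A'=P(A+\cN(v))$, and so $PA'=A'$.
Moreover
\[
\norm{A'}_\alpha\le C\rho,\qquad \norm{A'}_r\le C\norm{A}_r,\qquad
D_T(A')\le CD_T(A).
\]
The last bound holds because the two cocycles are conjugate by $e^v$.

Let $a=\norm{A'}_0\le C\rho$. We may assume $a>0$. By \eqref{eq:interp},
$\norm{A'}_\infty\le C\norm{A'}_{\alpha/4}\le Ca^{3/4}$. Put
\[
T'=\min\Big\{T,\ \frac{2}{c\alpha}\log\frac1a\Big\}.
\]
If $\rho$ is small, then $T'\norm{A'}_\infty\le1$. The Picard series then
gives, for $0\le t\le T'$,
\[
\Big\lVert(A')^t(x)-\Id-\int_0^tA'(\varphi_{t'}x)\,dt'\Big\rVert
\le C\big(T'\norm{A'}_\infty\big)^2\le Ca^{3/2}\log^2(1/a).
\]
Hence $E_{T'}(A')\le CD_T(A)+Ca^{3/2}\log^2(1/a)$. Now apply \eqref{eq:main} to
$A'=PA'$, with exponent $\alpha$ and time $T'$. We obtain
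\[
a\le C\big(D_T(A)+a^{3/2}\log^2(1/a)+a^2+e^{-c\alpha T}\norm{A'}_\alpha\big).
\]
For small $\rho$, the two middle terms can be absorbed into the left-hand side.
By \eqref{eq:young}, the last term is at most
$\kappa a+C_\kappa e^{-crT}\norm{A'}_r$. Taking $\kappa$ small completes the
proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:matrix}}
We remove the smallness hypothesis by means of Kalinin's theorem
\cite[Theorem~1.1]{Kal}: a H\"older $GL(d,\R)$-valued cocycle over a transitive
subshift of finite type, whose products along all periodic orbits equal $\Id$,
is the coboundary of a H\"older map.

\begin{lemma}\label{lem:kalinin}
Let $A:M\to\mathfrak g$ be H\"older, with $D_T(A)=0$ for all $T$. Then for
every sufficiently small $\alpha>0$ and every $\rho>0$ there is
$g_1\in C^\infty(M,G)$ with $\norm{g_1^*A}_\alpha<\rho$.
\end{lemma}

\begin{proof}
By \cite{Bo73}, the flow is a H\"older factor of a suspension, with H\"older
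roof, of a transitive subshift of finite type. Kalinin's theorem, applied to
the induced cocycle over the subshift, shows that $\norm{A^t(x)}$ is bounded
uniformly in $x\in M$ and $t\in\R$. For a bounded cocycle, Liv\v{s}ic's
argument \cite{Liv72} applies. Indeed, (S2) and variation of constants give
$\norm{A^t(x)-\Id}\le Cd(x,\varphi_tx)^\beta$, where $\beta<1$ is a H\"older
exponent of $A$. So the map $g_0(\varphi_tx_*)=A^t(x_*)$, defined on a dense
orbit, extends to a $\beta$-H\"older map $g_0:M\to G$. It satisfies
$Xg_0=Ag_0$. Thus $g_0\in\cY^\beta$ and $g_0^*A=0$.

Let $\alpha<\beta$, and let $S_\kappa$ be the operator $S$ of
Section~\ref{sec:split} with $\theta(t)$ replaced by
$\kappa^{-1}\theta(t/\kappa)$. Then $S_\kappa g_0\to g_0$ in $\cY^\alpha$ as
$\kappa\to0$. For fixed $\kappa$, the operator $S_\kappa$ is bounded from
$\cC^\alpha$ to $\cY^\alpha$, and $g_0$ is a limit in $\cC^\alpha$ of smooth
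matrix-valued maps. Hence $g_0$ is also a limit of such maps in $\cY^\alpha$.
Composing them with a smooth retraction onto $G$, defined near $g_0(M)$, we may
assume that they take values in $G$. The lemma follows, because $g\mapsto g^*A$
is continuous at $g_0$ as a map from $\cY^\alpha$ to $\cC^\alpha$.
\end{proof}

We claim that there is $C$ such that every $A$ with $\norm{A}_r\le B$ admits a
map $g$ with
\begin{equation}\label{eq:goal}
\begin{gathered}
\norm{g}_r+\norm{g^{-1}}_r+\norm{Xg}_r\le C,\\
\norm{g^*A}_0\le C\big(D_T(A)+e^{-crT}\big)\quad\text{for all }T>0.
\end{gathered}
\end{equation}
Since $g^*A$ is then bounded in $\cC^r$, Theorem~\ref{thm:matrix} follows from
this claim and \eqref{eq:interp}.

Suppose that the claim is false. For each integer $q$, choose $A_q$ with
$\norm{A_q}_r\le B$ such that no $g$ satisfies \eqref{eq:goal} with $C=q$. In
particular $g=\Id$ fails, so there are $T_q\to\infty$ with
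$D_{T_q}(A_q)\to0$. After passing to a subsequence, $A_q$ converges to a map
$A$ in $\cC^\alpha$ for every $\alpha<r$. Then $D_T(A)=0$ for all $T$.

Fix a small $\alpha$, let $\rho$ be given by Proposition~\ref{prop:gauge}, and
let $g_1$ be given by Lemma~\ref{lem:kalinin}. The maps $g_1^*A_q$ are bounded
in $\cC^r$ and satisfy $D_T(g_1^*A_q)\le CD_T(A_q)$. For large $q$ they also
satisfy $\norm{g_1^*A_q}_\alpha<\rho$. Proposition~\ref{prop:gauge} gives maps
$v_q$, bounded in $\cY^r$, such that $g=g_1e^{v_q}$ satisfies \eqref{eq:goal}
for $A_q$, with a constant independent of $q$. This is a contradiction for
large $q$. \qed

\end{document}
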